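\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Gam}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\nm}{\mathbf{n}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf Totally geodesic spheres and minimal models of Hilbert modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the minimal models of the Hilbert modular surfaces of prime discriminant, proving a conjecture of Hirzebruch and Van de Ven from 1974. We show that every such surface that is not rational has an effective canonical divisor consisting of totally geodesic curves and resolution curves. The proportionality principle for punctured spheres then identifies all the exceptional curves.
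\end{abstract}

\maketitle

\section{Introduction}

In all that follows, $p \equiv 1 \pmod 4$ is a prime, $\OO$ is the ring of integers of $\qq(\sqrt p)$, and $\chi = (\frac{\cdot}{p})$. We set $\Gam = \PSL_2(\OO)$ and $X = \hh^2/\Gam$. The \emph{Hilbert modular surface} $Y = Y(p)$ is obtained from $X$ by adding the cusps and resolving all singularities minimally. It contains the totally geodesic \emph{modular curves} $F_N$, whose definition is recalled in \S\ref{sec:Spheres}. See \cite{Hir73} and \cite{vdG} for background.

Hirzebruch and Van de Ven \cite{HV} showed that $Y$ is rational for $p \le 17$, has Kodaira dimension $0$ or $1$ for $29 \le p \le 73$, and is of general type for $p \ge 89$. It is never minimal. For $p > 17$ the curves $F_1$ and $F_4$ are exceptional, as are $F_2$ if $\chi(2) = 1$ and $F_3$ if $\chi(3) = 1$. Moreover, $F_1$ meets a $(-2)$-curve $A_1$ and a $(-3)$-curve $B_1$ of the resolution, and $F_2$ meets a $(-2)$-curve $A_2$. These three curves become exceptional in turn. Let $\pi : Y \to Y^0(p)$ be the contraction of all the curves just listed. Hirzebruch and Van de Ven conjectured that nothing more can be contracted, and our main purpose is to prove this.

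\begin{theorem}\label{thm:Minimal}
The surface $Y^0(p)$ is minimal for every $p > 17$.
\end{theorem}

Our analysis of totally geodesic spheres parallels the work of Di Cerbo and Stover on ball quotient compactifications \cite{DS}. They use proportionality to read off the canonical degree of a totally geodesic sphere from its number of punctures. Playing this against an effective canonical divisor, they find all exceptional curves on the compactifications birational to Abelian or bielliptic surfaces. In \S\ref{sec:Spheres} we carry out the first step on $Y$, where elliptic points must be counted along with the punctures.

\begin{theorem}\label{thm:Spheres}
Suppose that $p \ge 89$, $N < p$, and $\chi(N) = 1$.
\begin{enumerate}
\item If $N \le 4$, then $F_N$ is an exceptional curve. It is a sphere on which the punctures and elliptic points number three in total.

\item If $N \ge 5$ and $F_N$ is rational, then $K_Y \cdot F_N \ge 0$.

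\item If $5 \le N \le p/5$, then $F_N$ is disjoint from every curve contracted by $\pi$.
\end{enumerate}
\end{theorem}

In the setting of \cite{DS}, a suitable canonical divisor is supplied by the blowup. Here it has to be constructed, and this is done in \S\ref{sec:Canonical}.

\begin{theorem}\label{thm:Form}
For every $p > 17$ there is a nonzero Hilbert cusp form of weight two for $\SL_2(\OO)$ whose zeros lie on the curves $F_N$ with $N \le p/5$.
\end{theorem}

All of these forms are restrictions of a single automorphic product in six variables, found by Scheithauer \cite{Sch} and studied by Gritsenko and Wang \cite{GW}. One consequence is the following counterpart of \cite[Thms.\ 1.2 and 1.3]{DS}. Let $D \subset Y$ be the reduced divisor over the cusps, and let $E$ be the sum of the $(-3)$-curves over the quotient singularities.

\begin{corollary}\label{cor:Nef}
For $p \ge 89$, the exceptional curves on $Y$ are precisely the nonempty curves among $F_1, \dots, F_4$. The divisor $K_Y + \alpha(D + \frac13 E)$ is nef if and only if $\alpha \in [\frac34, 1]$.
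\end{corollary}

We now review earlier work on the conjecture. The cases $p \le 73$ are contained in \cite{HV}. Further small primes were treated by van der Geer and Van de Ven \cite{GV} and by Hirzebruch \cite{Hir80}. Freitag and Hermann used theta series to obtain minimality for certain families of discriminants; see \cite{Her} and \cite[Ch.\ VII]{vdG}. The idea of locating exceptional curves among the zeros of a well chosen cusp form is already present in their work. To our knowledge, the conjecture was open for general $p$. For two related families, low genus curves are known to be special once the parameter is large enough: see Bakker and Tsimerman \cite{BT} for modular diagonal quotient surfaces, and Li \cite{Li} for compact Shimura surfaces.

Restricting an automorphic product along a lattice embedding with few roots in its complement is the method that Kond\=o \cite{Kon} and Gritsenko, Hulek and Sankaran \cite{GHS07} used for moduli of K3 surfaces. Gritsenko and Wang restricted the product used here to paramodular threefolds. What we add is an embedding that works for every $p > 17$, and the analysis of the resulting divisor.

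Finally, Hirzebruch and Zagier extended the conjecture to composite discriminants \cite{HZ77}. We do not treat that extension.

\section{Totally geodesic spheres}\label{sec:Spheres}

We begin with the standard facts about $Y$ that we need; they can be found in \cite{Hir73}, \cite{HZ76}, and \cite[Chs.\ II and V]{vdG}. For $p > 5$, the quotient singularities of $X$ have type $(2;1,1)$, $(3;1,1)$, or $(3;1,2)$. They are resolved by a $(-2)$-curve, a $(-3)$-curve, and a pair of $(-2)$-curves, respectively. The narrow class number of $\OO$ is odd, and the totally positive units are squares.

Write $\nu'$ for the conjugate of $\nu \in \qq(\sqrt p)$, and consider the lattice
\[
\Lam = \left\{ \begin{pmatrix} a & \nu \\ \nu' & b \end{pmatrix} : a, b \in \zz,\ \nu \in \OO \right\}
\]
with quadratic form $Q = \det$ and bilinear form normalized by $(v,v) = 2Q(v)$. It is even, of signature $(2,2)$ and determinant $p$. The dual lattice $\Lam^*$ is obtained by allowing $\nu \in p^{-1/2}\OO$, and $Q$ is not integral on any nonzero class of $\Lam^*/\Lam$. The group $\SL_2(\OO)$ acts by $v \mapsto \gamma\, v\, {}^t\gamma'$. Since $\gamma' \equiv \gamma \pmod{\sqrt p}$, it acts trivially on $\Lam^*/\Lam$. For $z \in \hh^2$, put
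\[
Z(z) = \begin{pmatrix} z_1 z_2 & z_1 \\ z_2 & 1 \end{pmatrix} \in \Lam \otimes \cc.
\]
Then $(Z,Z) = 0$ and $(Z, \overline Z) < 0$, and if $\gamma$ has bottom row $(c, d)$ we have
\begin{equation}\label{eq:Automorphy}
\gamma\, Z(z)\, {}^t\gamma' = (c z_1 + d)(c' z_2 + d')\, Z(\gamma z).
\end{equation}

For $0 \ne v \in \Lam^*$, the set $H_v = \{z : (v, Z(z)) = 0\}$ is nonempty exactly when $Q(v) > 0$. It is then the graph of a holomorphic isometry of $\hh$. The curve $F_N \subset Y$ is the strict transform of the image of the union of the $H_v$ with $v$ primitive and $Q(v) = N/p$. \emph{We only consider $N < p$.} In this range $F_N$ is nonempty if and only if $\chi(N) = 1$, and it is then irreducible. Its normalization is the compactification of $H_v/\Gam_v$, where $\Gam_v \subset \Gam$ is the stabilizer of $H_v$. The orbifold $H_v/\Gam_v$ has Euler characteristic $-\psi(N)/6$, where
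\begin{equation}\label{eq:Volume}
\psi(N) = N \prod_{q \mid N} \left(1 + \frac{\chi(q)}{q}\right)
\end{equation}
and $q$ runs over primes.

Let $g$ be the genus of this orbifold, $k$ its number of punctures, and $e_2, e_3$ its numbers of elliptic points of orders two and three. The Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
\frac{\psi(N)}{6} = 2g - 2 + k + \frac{e_2}{2} + \frac{2 e_3}{3}.
\end{equation}
The number $\delta = D \cdot F_N - k \ge 0$ measures the failure of $F_N$ to cross $D$ transversally. The next formula is the analogue of the equality case of \cite[Prop.\ 2.1]{DS}. It is a rearrangement of a formula of Hirzebruch \cite[\S 4.3]{Hir73}.

\begin{proposition}\label{prop:Proportionality}
Suppose $p > 5$. Then
\begin{equation}\label{eq:Prop}
K_Y \cdot F_N = 4g - 4 + k + e_2 + e_3 - \delta.
\end{equation}
In particular, if $F_N$ is rational, then
\begin{equation}\label{eq:Bound}
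K_Y \cdot F_N \ge \frac{\psi(N) - 2k - 4\delta}{4} - 1.
\end{equation}
\end{proposition}

\begin{proof}
The $\qq$-divisor $K_Y + D + \frac13 E$ corresponds to Hilbert modular forms of weight two. These restrict to forms of weight four on $H_v$, so
\begin{equation}\label{eq:Degree}
\left(K_Y + D + \tfrac13 E\right) \cdot F_N = \frac{\psi(N)}{3}.
\end{equation}
Since $H_v$ is never tangent to a factor of $\hh^2$, an elliptic element fixing a point of $H_v$ preserves $H_v$ if and only if its differential is scalar. Hence the elliptic points of $H_v/\Gam_v$ are exactly the branches of $F_N$ through singularities of type $(2;1,1)$ and $(3;1,1)$. Each such branch meets the resolution curve once, transversally, at the point given by its tangent direction. Thus $E \cdot F_N = e_3$, and \eqref{eq:Prop} follows from \eqref{eq:GB} and \eqref{eq:Degree}. If $g = 0$, then \eqref{eq:GB} gives $e_2 + e_3 \ge \frac32(\psi(N)/6 - k + 2)$, which yields \eqref{eq:Bound}.
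\end{proof}

To control $k$ and $\delta$, we recall the structure of a cusp. After moving it to infinity, $\Gam$ is given by the matrices of determinant one in
\[
\begin{pmatrix} \OO & M \\ M^{-1} & \OO \end{pmatrix},
\]
where $M = \mathfrak{a}^{-2}$ and $\mathfrak a$ represents the ideal class of the cusp. The form $\nm(\mu) = \mu\mu'/\Nm(M)$ on $M$ is integral of discriminant $p$.

Let $\mu_j$, $j \in \zz$, be the consecutive lattice points on the boundary of the convex hull of the totally positive elements of $M$. Each pair $\mu_j, \mu_{j+1}$ is a basis of $M$, and $\mu_{j-1} + \mu_{j+1} = b_j \mu_j$ with $b_j \ge 2$. The components $S_j$ of $D$ over the cusp correspond to the $\mu_j$ modulo squares of units, and $K_Y \cdot S_j = b_j - 2$. There are local coordinates $u, w$ with $S_j = \{u = 0\}$, $S_{j+1} = \{w = 0\}$, and
\[
2\pi i\, z_1 = \mu_j \log u + \mu_{j+1} \log w, \qquad 2\pi i\, z_2 = \mu_j' \log u + \mu_{j+1}' \log w.
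\]

The branches of $F_N$ at the cusp come from the lines
\begin{equation}\label{eq:Line}
\mu' z_1 - \mu z_2 = \frac{c}{s} \sqrt p\, \Nm(M).
\end{equation}
Here $\mu \in M$ is primitive and totally positive, $s \ge 1$ and $c$ are coprime integers, and $s^2 \nm(\mu) = N$. We call $\nm(\mu)$ the \emph{norm} of the branch. The branches correspond bijectively to the choices of $\mu$ modulo squares of units and of $c$ modulo $s$. As the cusp and $\mu$ vary, $\mu M^{-1}$ runs once through the ideals of norm $N/s^2$ that are primitive, i.e., divisible by no rational prime. If there are $r(N/s^2)$ such ideals, it follows that
\begin{equation}\label{eq:Count}
F_N \text{ has exactly } \varphi(s)\, r(N/s^2) \text{ branches of norm } N/s^2.
\end{equation}

\begin{lemma}\label{lem:Cusp}
Suppose $p \ge 89$.
\begin{enumerate}
\item A branch of norm less than $13$ has $\mu = \mu_j$ for some $j$. It meets $S_j$ transversally at a smooth point of $D$, and no other branch of a modular curve passes through that point.

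\item A branch of norm less than $27$ meets $D$ with multiplicity at most two.

\item We have $b_j \ge 11/\nm(\mu_j)$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n_j = \nm(\mu_j)$ and write
\[
\nm(a \mu_j + b \mu_{j+1}) = n_j a^2 + t_j ab + n_{j+1} b^2.
\]
Then $t_j > 0$ and $t_j^2 = p + 4 n_j n_{j+1} \ge 93$. As $t_j$ is odd, $t_j \ge 11$. Pairing the relation $\mu_{j-1} + \mu_{j+1} = b_j\mu_j$ with $\mu_j$ gives $t_{j-1} + t_j = 2 b_j n_j$, which proves (3).

Given a branch, write $\mu = a \mu_j + b \mu_{j+1}$ with $a \ge 1$ and $b \ge 0$ coprime. The branch is parametrized by $(u,w) = (c_1 \zeta^a, c_2 \zeta^b)$ with $c_1 c_2 \ne 0$, so it meets $D$ with multiplicity $a + b$. If $b \ge 1$, the branch passes through a node of $D$ and its norm is at least $1 + 11 + 1 = 13$. If moreover $a + b \ge 3$, its norm is at least $4 + 22 + 1 = 27$. If $b = 0$, the branch is $\{w = c_2\}$, and it is determined by the point where it meets $S_j$. This proves (1) and (2).
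\end{proof}

We also need to know when two modular curves can cross inside $X$.

\begin{lemma}\label{lem:Crossing}
Let $v, w \in \Lam^*$ be linearly independent, with $Q(v) = N_1/p$ and $Q(w) = N_2/p$, and suppose that $z \in H_v \cap H_w$. Then $4 N_1 N_2 \ge 3p$. If $N_1 N_2 < p$, then $z$ lies over a singularity of type $(3;1,1)$.
\end{lemma}

\begin{proof}
The plane $P$ spanned by $v$ and $w$ is positive definite. Put $b = p\,(v,w) \in \zz$. The lattice $\zz v + \zz w$ has determinant $(4N_1N_2 - b^2)/p^2$. Since $\Lam^*/\Lam$ has order $p$, this lattice has a basis with one vector in $\Lam$, so its determinant equals $\Delta/p$ for an integer $\Delta > 0$. From $4N_1N_2 - b^2 = p\Delta$ we get $\Delta \equiv 0, 3 \pmod 4$. Hence $\Delta \ge 3$.

If $N_1N_2 < p$, then $\Delta = 3$. The same lower bound applies to $P \cap \Lam^*$, so $v, w$ is a basis of that lattice. Therefore $P^\perp \cap \Lam$ has determinant $p \cdot \Delta/p = 3$. Being even and negative definite, it has a basis $x_1, x_2$ with $Q(x_i) = -1$ and $(x_1, x_2) = 1$. The matrix $\gamma = x_1 x_2^{-1}$ lies in $\SL_2(\OO)$, has trace $-1$, and acts on $\Lam$ as the product of the reflections in $x_1$ and $x_2$. It thus has order three and fixes $v$, $w$, and $z$. As it preserves $H_v$, its differential at $z$ is scalar.
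\end{proof}

With these lemmas in hand, we can prove Theorem \ref{thm:Spheres}.

\begin{proof}[Proof of Theorem \ref{thm:Spheres}]
We start with (1). For $N \le 4$, formulas \eqref{eq:Volume} and \eqref{eq:Count} give the first two rows of the following table. Then \eqref{eq:GB} forces $g = 0$ and determines the last row.
\[
\begin{array}{c|ccccc}
 & F_1 & F_2 & F_3 & F_4,\ \chi(2) = 1 & F_4,\ \chi(2) = -1 \\ \hline
\psi(N) & 1 & 3 & 4 & 6 & 2 \\
k & 1 & 2 & 2 & 3 & 1 \\
(e_2, e_3) & (1,1) & (1,0) & (0,1) & (0,0) & (0,2)
\end{array}
\]
In every case $k + e_2 + e_3 = 3$, and $\delta = 0$ by Lemma \ref{lem:Cusp}. So $K_Y \cdot F_N = -1$ by \eqref{eq:Prop}.

Since $64 < 3p$, Lemma \ref{lem:Crossing} shows that the curves $H_v$ lying over $F_1, \dots, F_4$ are pairwise disjoint. Consequently each point of $X$ lies on at most one branch of these curves. None of them passes through a point of type $(3;1,2)$, as the stabilizer would permute three distinct curves $H_v$ there. Together with Lemma \ref{lem:Cusp}(1), this shows that $F_1, \dots, F_4$ are smooth and pairwise disjoint, and (1) follows. Their elliptic points of order two give $A_1$ and $A_2$, and the elliptic point of order three on $F_1$ gives $B_1$.

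We turn to (2). By \eqref{eq:Bound}, it suffices to show that
\begin{equation}\label{eq:Goal}
\psi(N) > 2k + 4\delta.
\end{equation}
This is clear if $k = 0$, since then $\delta = 0$. Suppose that $k > 0$. By \eqref{eq:Count} we can write $N = N_0 n^2$, where the primes dividing $N_0$ split in $\OO$ and those dividing $n$ are inert.

We claim that the normalization of $F_N$ dominates the modular curve $X_0(N_0)$. By \eqref{eq:Count} there is a branch \eqref{eq:Line} with $s = n$ and $\nm(\mu) = N_0$. The corresponding curve $H_v$ is the image of the diagonal of $\hh^2$ under
\[
T = \begin{pmatrix} \mu & \nu \\ 0 & 1 \end{pmatrix}
\]
for some $\nu \in n^{-1}M$. Let $\gamma$ represent an element of $\Gam_v$, and put $h = T^{-1}\gamma T$. Since $h$ preserves the diagonal, $h' = \pm h$. Let $\mathfrak b = \mu M^{-1}$, a primitive ideal of norm $N_0$. At each prime $q \mid pN_0$ we have $\nu \in M \otimes \zz_q$, and hence
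\[
h \in \begin{pmatrix} \OO & \mathfrak b^{-1} \\ \mathfrak b & \OO \end{pmatrix} \otimes \zz_q.
\]
If $h' = -h$, the entries of $h$ lie in $\sqrt p\,\qq$, and taking $q = p$ shows that $p$ divides $\det h = 1$. So $h \in \SL_2(\qq)$. Now $\mathfrak b^{-1} \cap \qq = \zz$ and $\mathfrak b \cap \qq = N_0\zz$, so $h$ satisfies the conditions defining $\Gam_0(N_0)$ at every $q \mid N_0$. The matrices $h$ have bounded denominators, so they also preserve a lattice at each other prime, and the standard one at almost all primes. They therefore preserve a pair of lattices in $\qq^2$ with cyclic quotient of order $N_0$. Thus $\Gam_v$ is conjugate into $\Gam_0(N_0)$, as claimed.

Since $F_N$ is rational, $X_0(N_0)$ has genus zero. It is classical that $N_0$ is then one of the fifteen numbers below. We also list $\psi(N_0)$, the number $k_0$ of branches of $F_{N_0}$ at the cusps, and the number $k_0'$ of those with norm at least $13$.
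\[
\begin{array}{c|ccccccccccccccc}
N_0 & 1 & 2 & 3 & 4 & 5 & 6 & 7 & 8 & 9 & 10 & 12 & 13 & 16 & 18 & 25 \\ \hline
\psi(N_0) & 1 & 3 & 4 & 6 & 6 & 12 & 8 & 12 & 12 & 18 & 24 & 14 & 24 & 36 & 30 \\
k_0 & 1 & 2 & 2 & 3 & 2 & 4 & 2 & 4 & 4 & 4 & 6 & 2 & 6 & 8 & 6 \\
k_0' & 0 & 0 & 0 & 0 & 0 & 0 & 0 & 0 & 0 & 0 & 0 & 2 & 2 & 4 & 2
\end{array}
\]
By \eqref{eq:Volume}, we have $\psi(N) = n\varphi(n)\psi(N_0)$. By \eqref{eq:Count}, the branches of $F_N$ have the same norms as those of $F_{N_0}$, each occurring $\varphi(n)$ times as often. All these norms are less than $27$, so Lemma \ref{lem:Cusp} gives $k = \varphi(n)k_0$ and $\delta \le \varphi(n)k_0'$. Hence \eqref{eq:Goal} holds whenever
\[
n\,\psi(N_0) > 2k_0 + 4k_0'.
\]
The table shows that this fails only when $n = 1$ and $N_0 \le 4$, or when $n = 2$ and $N_0 = 1$. In these cases $N \le 4$, which proves (2).

It remains to prove (3). By Lemma \ref{lem:Cusp}(1), $F_N$ does not meet $F_1, \dots, F_4$ on $D$. Since $12N < 3p$, Lemma \ref{lem:Crossing} shows that the image of $F_N$ in $X$ misses the images of $F_1$, $F_2$, and $F_3$. Thus $F_N$ is disjoint from these three curves and from $A_1$, $B_1$, $A_2$. Since $4N < p$, the same lemma shows that the images of $F_N$ and $F_4$ can only meet at points of type $(3;1,1)$. Their branches there have different tangent directions, so they are separated on $Y$.
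\end{proof}

We end the section by checking that $\pi$ does not turn any further resolution curve into an exceptional curve. Omitting the terms for curves that do not occur, we have
\begin{equation}\label{eq:Discrepancy}
K_Y = \pi^*K_{Y^0} + R, \qquad R = (4F_1 + 2A_1 + B_1) + (2F_2 + A_2) + F_3 + F_4.
\end{equation}

\begin{lemma}\label{lem:Resolution}
Suppose $p \ge 89$, and let $C$ be a resolution curve other than $A_1$, $B_1$, $A_2$. Then $(K_Y - R) \cdot C \ge 0$.
\end{lemma}

\begin{proof}
First let $C = S_j$. Lemma \ref{lem:Cusp}(1) and the description \eqref{eq:Line} of the branches show that $R \cdot S_j = 5, 2, 1, 1$ when $\nm(\mu_j) = 1, 2, 3, 4$, respectively, and that $R \cdot S_j = 0$ otherwise. In these four cases, Lemma \ref{lem:Cusp}(3) gives $K_Y \cdot S_j = b_j - 2 \ge 9, 4, 2, 1$. In all cases $b_j - 2 \ge 0$.

Now let $C$ lie over a quotient singularity, so that $K_Y \cdot C \ge 0$. By the proof of Theorem \ref{thm:Spheres}(1), either $R \cdot C = 0$, or $C$ is a $(-3)$-curve met by a single branch of $F_3$ or $F_4$. In the second case $K_Y \cdot C = 1 = R \cdot C$.
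\end{proof}

\section{A totally geodesic canonical divisor}\label{sec:Canonical}

We now construct the cusp forms of Theorem \ref{thm:Form} and deduce the main theorem.

\medskip

\noindent
\textbf{An automorphic product of weight two.}

\medskip

Let $S = \zz^5/\zz(1,1,1,1,1)$, with quadratic form
\[
Q(a) = \frac12 \sum_{i<j} (a_i - a_j)^2 = \frac12\left(5\sum a_i^2 - \Big(\sum a_i\Big)^2\right).
\]
This is the even positive definite lattice $A_4^*(5)$. Its dual $S^*$ consists of the vectors $\rho \in \zz^5$ with $\sum \rho_i = 0$, where
\[
(\rho, a) = \sum \rho_i a_i, \qquad (\rho, \rho) = \frac15 \sum \rho_i^2.
\]
Let $U_1$ and $U_2$ be hyperbolic planes, and set
\[
L = U_1 \oplus U_2 \oplus S,
\]
an even lattice of signature $(6,2)$. We call $r \in L^*$ a \emph{root} if $(r,r) = \frac25$. The roots in $S^*$ are the functionals $a \mapsto a_i - a_j$.

Let $\Omega$ be one of the two components of $\{Z \in L \otimes \cc : (Z,Z) = 0,\ (Z, \overline Z) < 0\}$. Let $G$ be the group of isometries of $L$ of determinant one that preserve $\Omega$ and act trivially on $L^*/L$.

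\begin{theorem}[Scheithauer \cite{Sch}, Gritsenko--Wang \cite{GW}]\label{thm:Product}
There is a $G$-invariant holomorphic function $\Phi$ on $\Omega$, homogeneous of degree $-2$, whose zero set is the union of the hyperplane sections $r^\perp \cap \Omega$ over all roots $r \in L^*$.
\end{theorem}

The form $\Phi$ is a Borcherds product \cite{Bor} of singular weight. Scheithauer constructs it on the isometric lattice $U \oplus U(5) \oplus A_4$. Gritsenko and Wang, who use the opposite sign for the quadratic form, identify it with the additive lift of the theta block $\eta(\tau)^{-6}\prod_{i<j}\vartheta(\tau, z_i - z_j)$.

\medskip

\noindent
\textbf{Embedding the Hilbert lattice.}

\medskip

We want to embed $\Lam$ in $L$ so that it is orthogonal to no root. The arithmetic input is the following.

\begin{lemma}\label{lem:Regular}
For every $p > 17$ there is a vector $a \in S$ with pairwise distinct coordinates such that $m = Q(a)$ satisfies $4m < 5p$ and $p$ is a square modulo $4m$.
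\end{lemma}

\begin{proof}
If $p \equiv \pm 1 \pmod 5$, take $a = (0,1,2,3,4)$. Then $m = 25$, we have $p \ge 29$, and $p$ is a square modulo $100$.

If $p \equiv \pm 2 \pmod 5$, we find $a$ with $m = p$. This suffices because $p^2 \equiv p \pmod{4p}$. Suppose that $t$ is an odd integer with
\begin{equation}\label{eq:Window}
t^2 \equiv 2p \pmod 5, \qquad \frac{t^2}{2} < p < \frac{4t^2}{3}.
\end{equation}
Then $\ell = (2p - t^2)/5$ is a positive integer, and $\ell \equiv 5 \pmod 8$. By Legendre's theorem, $\ell = u^2 + v^2 + w^2$. The three squares must be congruent to $0$, $1$, and $4$ modulo $8$ in some order. So they are distinct, and $u + v + w$ is odd. Define
\[
a = \left(0,\ \frac{t + u + v + w}{2},\ \frac{t + u - v - w}{2},\ \frac{t - u + v - w}{2},\ \frac{t - u - v + w}{2}\right).
\]
Then $\sum a_i = 2t$ and $\sum a_i^2 = t^2 + \ell$, so $Q(a) = (t^2 + 5\ell)/2 = p$. The last four coordinates are distinct because $u^2, v^2, w^2$ are distinct. They are nonzero because \eqref{eq:Window} gives $t^2 > 3\ell \ge (|u| + |v| + |w|)^2$.

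We still have to find $t$. The intervals in \eqref{eq:Window} for two values $t_1 < t_2$ overlap as soon as $t_2/t_1 < \sqrt{8/3}$. If $p \equiv 2 \pmod 5$, the admissible values are $t \equiv \pm 3 \pmod{10}$. Those with $t \ge 13$ cover all $p \ge 85$, and $t = 7$ covers the remaining prime $37$. If $p \equiv 3 \pmod 5$, the admissible values are $t \equiv \pm 1 \pmod{10}$. Those with $t \ge 19$ cover all $p \ge 181$, while $t = 9, 11$ cover $41 \le p \le 161$. This leaves only $p = 173$, for which we take $a = (0,1,4,7,10)$.
\end{proof}

\begin{proposition}\label{prop:Embedding}
For every $p > 17$ there is an isometric embedding $\Lam \hookrightarrow L$ whose image is orthogonal to no root.
\end{proposition}

\begin{proof}
Take $a$ and $m$ as in Lemma \ref{lem:Regular}, and write $p = x^2 - 4mc$ with $x, c \in \zz$. Let $e, f$ be an isotropic basis of $U_2$ with $(e,f) = 1$. The vectors
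\[
y_1 = a + xe, \qquad y_2 = f + ce
\]
span a lattice $B$ with Gram matrix $\left(\begin{smallmatrix} 2m & x \\ x & 2c \end{smallmatrix}\right)$. Thus $U_1 \oplus B$ is even, of signature $(2,2)$ and determinant $p$. By Milgram's formula, these data determine the discriminant form. Hence $U_1 \oplus B$ is isometric to $\Lam$ by \cite[Cor.\ 1.13.3]{Nik}.

Suppose that a root $r$ is orthogonal to $U_1 \oplus B$. Then $r = \alpha e + \beta f + \rho$ with $\alpha, \beta \in \zz$ and $\rho \in S^*$, and
\[
(\rho, a) = -x\beta, \qquad \alpha = -c\beta.
\]
If $\beta = 0$, then $r = \rho$ is a root in $S^*$ orthogonal to $a$. This is impossible because the coordinates of $a$ are distinct. If $\beta \ne 0$, the Cauchy--Schwarz inequality gives
\[
(r,r) = (\rho,\rho) + 2\alpha\beta \ge \frac{x^2\beta^2}{2m} - 2c\beta^2 = \frac{p\beta^2}{2m} > \frac25,
\]
which is again a contradiction.
\end{proof}

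\medskip

\noindent
\textbf{The proof of Theorem \ref{thm:Form}.}

\medskip

Regard $\Lam$ as a sublattice of $L$ by Proposition \ref{prop:Embedding}. Composing with $-1$ on $U_1$ if necessary, we may assume that $Z(z) \in \Omega$ for $z \in \hh^2$. Define
\[
\phi(z) = \Phi(Z(z)).
\]

We first check modularity. Extend the action of $\gamma \in \SL_2(\OO)$ on $\Lam \otimes \qq$ by the identity on its orthogonal complement. Every $y \in L^*$ projects to a vector $y_\Lam \in \Lam^*$, and $(\gamma - 1)y = (\gamma - 1)y_\Lam \in \Lam$. The extension therefore preserves $L$ and acts trivially on $L^*/L$, so it lies in $G$. By \eqref{eq:Automorphy}, $\phi$ is a Hilbert modular form of weight two.

Next we locate the zeros. We have $\phi(z) = 0$ exactly when $(r_\Lam, Z(z)) = 0$ for some root $r$. By Proposition \ref{prop:Embedding}, each $r_\Lam$ is a nonzero vector of $\Lam^*$. So the zero set is a countable union of curves $H_{r_\Lam}$, and $\phi$ is not identically zero. The complement of $\Lam$ in $L$ is positive definite, whence
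\[
Q(r_\Lam) \le Q(r) = \frac15.
\]
Passing to the primitive vector on the same line, we see that each nonempty $H_{r_\Lam}$ lies over a curve $F_N$ with $N \le p/5$.

Finally we show that $\phi$ vanishes at the cusps. A cusp corresponds to a primitive isotropic vector $\varepsilon \in \Lam$. Since $\Lam^*/\Lam$ has no nonzero isotropic class, $(\varepsilon, \Lam) = \zz$, and so $(\varepsilon, L) = \zz$. By Eichler's criterion \cite[Prop.\ 3.3]{GHS09}, $\varepsilon$ is $G$-equivalent to an isotropic basis vector $\varepsilon_0$ of $U_1$. The constant term of $\phi$ at the cusp is thus a multiple of the constant term of $\Phi$ in the tube domain attached to $\varepsilon_0$. The latter is the limit of $\Phi(iy)$ as $y$ tends to infinity along any ray in the open cone of that tube domain, which lies in $(U_2 \oplus S) \otimes \mathbb{R}$. Choose the ray inside $U_2 \otimes \mathbb{R}$. It is orthogonal to the roots in $S^*$, so $\Phi$ vanishes along it, and the constant term is zero. \qed

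\medskip

\noindent
\textbf{The proof of Theorem \ref{thm:Minimal}.}

\medskip

For $p = 29, 37, 41, 53, 61, 73$, the surface $Y$ has Kodaira dimension $0$ or $1$ and $K_Y^2 = -4, -5, -6, -4, -5, -7$, respectively \cite{HV}. In each case $K_{Y^0}^2 = 0$, so $Y^0$ is minimal, as Hirzebruch and Van de Ven knew. We may therefore assume that $p \ge 89$.

Cusp forms of weight two define holomorphic $2$-forms on $Y$ \cite[Ch.\ III]{vdG}. By Theorem \ref{thm:Form}, the divisor $W$ of $\phi\, dz_1 \wedge dz_2$ is thus an effective canonical divisor. Its components are resolution curves and curves $F_N$ with $N \le p/5$.

Suppose that $C_0 \subset Y^0$ is an exceptional curve, and let $C \subset Y$ be its strict transform. Since $\pi_*W$ is an effective canonical divisor and $K_{Y^0} \cdot C_0 = -1$, the curve $C$ is a component of $W$. It is rational, it is not contracted by $\pi$, and \eqref{eq:Discrepancy} gives
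\[
(K_Y - R) \cdot C = -1.
\]
By Lemma \ref{lem:Resolution}, $C$ is not a resolution curve. So $C = F_N$ with $5 \le N \le p/5$. But then Theorem \ref{thm:Spheres} gives $K_Y \cdot C \ge 0$ and $R \cdot C = 0$. This contradiction shows that $Y^0$ is minimal. \qed

\begin{proof}[Proof of Corollary \ref{cor:Nef}]
An irreducible curve $C$ with $K_Y \cdot C < 0$ is a component of $W$ and has $C^2 < 0$, so it is exceptional. Resolution curves have nonnegative canonical degree. By Theorem \ref{thm:Spheres}, the possible $C$ are therefore exactly the nonempty curves among $F_1, \dots, F_4$.

Put $K_\alpha = K_Y + \alpha(D + \frac13 E)$. For $N \le 4$, equation \eqref{eq:Degree} gives
\[
K_\alpha \cdot F_N = -1 + \alpha\left(1 + \frac{\psi(N)}{3}\right).
\]
These numbers are all nonnegative if and only if $\alpha \ge \frac34$, the extreme case being $F_1$. On a resolution curve $C$ we have $K_\alpha \cdot C = (1 - \alpha)K_Y \cdot C$. Taking $C = B_1$, we see that these numbers are all nonnegative if and only if $\alpha \le 1$. Every other curve meets $K_Y$, $D$, and $E$ nonnegatively.
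\end{proof}

\end{document}
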